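\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\ind{\mathrm{ind}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\dvol{\,d\mathrm{vol}}

\begin{document}

\title[Gap Theorem using Morse theory]{Gap Theorem on Riemannian manifolds using Morse theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof, without Ricci flow, of the gap Theorem of Chan and Lee for manifolds with non-negative complex sectional curvature. The proof combines the Morse inequality between geodesics of index zero and one with bounds on their Jacobians which are linear in the curvature. It needs only non-negative sectional curvature, and it gives the optimal decay condition: such a complete non-compact manifold is flat if its average scalar curvature decays faster than quadratically along one sequence of concentric balls.
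\end{abstract}

\maketitle

\section{Introduction}

On a complete connected Riemannian manifold $(M^n,g)$ with scalar curvature $\mathcal{R}$, consider the scaling invariant average
$$k(x,r)=r^2\fint_{B(x,r)}\mathcal{R}\dvol .$$
If the sectional curvature $\mathrm{K}(g)$ is non-negative, then $\mathcal{R}$ and $|\Rm|$ are comparable up to dimensional constants. The gap problem asks how small $k$ has to be at large scales to force flatness.

Gap Theorems under point-wise decay go back to Mok-Siu-Yau \cite{MSY} and Greene-Wu \cite{GW}, see also \cite{ESS,Drees}. For K\"ahler manifolds with non-negative bisectional curvature, Ni \cite{Ni} showed that $k(x_0,r)=o(1)$ at a single point is enough. In the Riemannian case, Chan-Lee \cite[Theorem 1.1]{CL1} proved that a complete non-compact manifold of dimension $n\geq3$ with non-negative complex sectional curvature, $\mathrm{K}^{\mathbb C}(g)\geq 0$, is flat provided that
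\begin{equation}\label{CL}
\int_0^{\infty}s\left(\fint_{B(x,s)}|\Rm|\dvol\right)ds<\e_0(n)\quad\text{for all }x\in M.
\end{equation}
Since no volume growth is assumed, they develop heat kernel estimates and an existence theory for possibly collapsed Ricci flows, and they conclude by Brendle's Harnack inequality. Deruelle-Lee-Schulze-Simon-Topping \cite{DLSST} extended the result, for $n\geq4$, to weakly PIC1 manifolds with sectional curvature bounded below. For dimension three, see also \cite{CLL}.

The work closest to ours is the recent paper of Chan-Lee \cite{CL2}, which keeps $\mathrm{K}^{\mathbb C}(g)\geq0$ and weakens \eqref{CL} to $k(x_0,r)=o(1)$. That proof runs the Ricci flow on the compact approximations of Cabezas-Rivas and Wilking, and uses the convergence Theorem of Brendle-Schoen and Petrunin's curvature integral estimate. We show that classical facts about the geodesics of the given metric suffice, and that they give more.

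\begin{thm}\label{thm:gap}
Let $(M^n,g)$, $n\geq 2$, be a complete non-compact manifold with $\mathrm{K}(g)\geq 0$. If
$$\liminf_{r\to+\infty}k(x_0,r)=0$$
for some $x_0\in M$, then $(M,g)$ is flat.
\end{thm}

Theorem~\ref{thm:gap} contains \cite[Theorem 1.1]{CL1}, with any finite $\e_0$. Indeed, $\mathrm{K}^{\mathbb C}\geq0$ implies $\mathrm{K}\geq 0$, and \eqref{CL} at one point $x_0$ gives $\int_1^\infty s^{-1}k(x_0,s)\,ds<\infty$, so that $\liminf_{r\to+\infty} k(x_0,r)=0$. It also contains the gap Theorem of \cite{CL2}. The Ricci flow existence results of these papers and the statements under PIC1 are not addressed here.

The value $0$ cannot be replaced by a small positive constant, as one sees from the product of $\R^{n-2}$ with a rounded two-dimensional cone of angle close to $2\pi$. The Eguchi-Hanson metric shows that $\Ric\geq0$ is not enough in general.

We deduce Theorem~\ref{thm:gap} from a volume estimate on the universal cover. Write $V(x,r)$ for the volume of $B(x,r)$ and $\omega_n$ for the volume of the unit ball in $\R^n$.

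\begin{thm}\label{thm:volume}
Let $(M^n,g)$ be a complete, non-compact and simply connected manifold with $\mathrm{K}(g)\geq0$, and let $x_0\in M$. Then there is $\Lambda=\Lambda(M,g,x_0)>0$ such that for all $r\geq\Lambda$ and $\delta\in(0,1]$,
\begin{equation}\label{volume}
\frac{V(x_0,(1+\delta)r)}{\omega_nr^n}\geq 1-\left(\frac{72}{\delta}\right)^n k(x_0,9r).
\end{equation}
\end{thm}

The idea is as follows. If $k$ is small, the Jacobian of $\exp_x$ at a typical point $x$, integrated over the geodesics of index zero and length less than $r$, is almost $\omega_nr^n$. This may overcount $V(x,r)$, because many such geodesics can end at the same point; this is how collapsing would occur. By Morse theory, each extra geodesic of index zero forces one of index one. The main observation is that at index one the Jacobian is still bounded \emph{linearly} by the integral of $\Ric$ along the geodesic. After averaging in $x$, the overcount is therefore controlled by $k$.

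The individual tools are known. Counting geodesics by the Jacobian of $\exp_x$ and comparing with the topology of the path space is due to Berger-Bott \cite{BB}. Lemma~\ref{lma:det} is the determinant formula of Gel'fand-Yaglom \cite{GY} and Levit-Smilansky \cite{LS}, and bounding an index by a trace is the Birman-Schwinger argument. The loop contraction in Lemma~\ref{lma:loops} follows ideas of Gromov \cite{Gromov} and Nabutovsky-Rotman \cite{NR} for closed manifolds. Averaging $\Ric$ over the geodesic flow is as in Green \cite{Green}. Lemma~\ref{lma:cover} is the covering Lemma of Kapovitch-Wilking \cite{KW}, used for the same purpose in \cite{CL2}. We prove all of these Lemmas. Apart from standard analysis, we quote only the finite dimensional model of the path space, the Cheeger-Gromoll convex sets, Liouville's Theorem and Bishop-Gromov volume comparison.

\section{Some preliminaries on geodesics}

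In this section $(M^n,g)$ is complete. For $v\in T_xM$, let $\gamma_v(s)=\exp_x(sv)$, $s\in[0,1]$, and let $\ind(v)$ be the Morse index of $\gamma_v$ with fixed end points. Put
$$J(v)=|\det (d\exp_x)_v|,\qquad \tau(v)=\int_0^1s(1-s)\,\Ric(\gamma_v',\gamma_v')\,ds .$$

\subsection{Jacobian estimates}
When $\mathrm{K}(g)\geq0$, these three quantities can be read from one sequence of positive numbers.

\begin{lma}\label{lma:det}
Suppose $\mathrm{K}(g)\geq0$. For each $v\in TM$ there is a sequence $\lambda_1\geq\lambda_2\geq\dots>0$, possibly finite or empty, such that
$$J(v)=\prod_j|1-\lambda_j|,\qquad \tau(v)=\sum_j\lambda_j,\qquad \ind(v)=\#\{j:\lambda_j>1\}.$$
\end{lma}

\begin{proof}
In a parallel orthonormal frame along $\gamma_v$, the Jacobi equation is $u''+Au=0$, where $A(s)$ is symmetric, $A\geq0$ and $\operatorname{tr}A=\Ric(\gamma_v',\gamma_v')$. On $W^{1,2}_0([0,1],\R^n)$ with inner product $(u,w)=\int_0^1\langle u',w'\rangle$, define $T$ by $(Tu,w)=\int_0^1\langle Au,w\rangle$. This operator is compact, self-adjoint and non-negative. Let $\lambda_j$ be its positive eigenvalues, listed with multiplicity. The index form is $(u-Tu,u)$, which gives the formula for $\ind(v)$.

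For $z\in\mathbb{C}$, let $Y_z$ be the matrix solution of
$$Y_z''+zAY_z=0,\qquad Y_z(0)=0,\qquad Y_z'(0)=I,$$
and let $D(z)=\det Y_z(1)$. Then $J(v)=|D(1)|$. Iterating the equation $Y_z(s)=sI-z\int_0^s(s-t)A(t)Y_z(t)\,dt$ gives a power series
$$Y_z(1)=I-z\int_0^1t(1-t)A(t)\,dt+\cdots$$
whose $m$-th coefficient has operator norm at most $(\max\|A\|)^m/(2m+1)!$. Hence $D$ is entire of order at most $\frac12$, with $D(0)=1$ and $D'(0)=-\tau(v)$. By Hadamard's factorization Theorem,
$$D(z)=\prod_j\left(1-\frac{z}{z_j}\right),\qquad\text{and so}\qquad \tau(v)=\sum_j\frac1{z_j},$$
where $z_j$ are the zeros of $D$ with multiplicity. It remains to identify the $1/z_j$ with the $\lambda_j$.

The complex solutions of $u=zTu$ are the fields $u=Y_za$ with $a\in\ker Y_z(1)$. So the zeros of $D$ are the numbers $1/\lambda_j$, and we only have to show that each zero $z_0>0$ has order $m=\dim\ker Y_{z_0}(1)$. Write $Y=Y_{z_0}$ and $Z=\partial_zY_z|_{z=z_0}$. The equation gives
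$$\big((Y')^{\top}Y-Y^{\top}Y'\big)'=0,\qquad \big((Y')^{\top}Z-Y^{\top}Z'\big)'=Y^{\top}AY .$$
Let $0\neq a\in\ker Y(1)$ be real and $u=Ya$. Integrating both identities shows that $u'(1)$ is orthogonal to the image of $Y(1)$, while
$$\langle u'(1),Z(1)a\rangle=\int_0^1\langle Au,u\rangle=\frac1{z_0}\int_0^1|u'|^2>0 .$$
Thus $Z(1)a$ is not in the image of $Y(1)$. Choose a basis $e_1,\dots,e_n$ whose first $m$ vectors span $\ker Y(1)$. As $z\to z_0$, the vectors $Y_z(1)e_i/(z-z_0)$ for $i\leq m$ and $Y_z(1)e_i$ for $i>m$ converge to $Z(1)e_i$ and $Y(1)e_i$ respectively, and these limits are linearly independent. Hence the order is exactly $m$.
\end{proof}

Let $\chi_i$ be the characteristic function of $\{v:\ind(v)=i\}$. It is measurable because the index is lower semi-continuous.

\begin{prop}\label{prop:Jac}
If $\mathrm{K}(g)\geq0$, then on $TM$,
$$\chi_0J\geq1-\tau\qquad\text{and}\qquad\chi_1J\leq\tau .$$
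\end{prop}

\begin{proof}
If $\ind(v)=0$, all $\lambda_j$ lie in $(0,1]$ and $J=\prod(1-\lambda_j)\geq1-\sum\lambda_j$. Otherwise $\tau\geq\lambda_1>1$ and the first inequality is trivial. If $\ind(v)=1$, then $J=(\lambda_1-1)\prod_{j\geq2}(1-\lambda_j)\leq\lambda_1\leq\tau$. Otherwise the second inequality says $\tau\geq0$.
\end{proof}

\subsection{Morse inequality for short paths}
By a \emph{path} we mean a broken geodesic parametrized on $[0,1]$ with constant speed. We write $|\alpha|$ for its length, $\alpha^{-1}$ for its reverse, and $\alpha\beta$ for $\alpha$ followed by $\beta$. The notation $\alpha\sim_L\beta$ means that there is a continuous homotopy from $\alpha$ to $\beta$, with fixed end points, through curves of length less than $L$. Monotone reparametrization does not affect this relation, and a piece $\sigma^{-1}\sigma$ can be cancelled without increasing length.

Let $N_i(x,y;L)$ be the number of geodesics from $x$ to $y$ with index $i$ and length less than $L$.

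\begin{lma}\label{lma:Morse}
Let $x,y\in M$ and $0<r\leq L$.
\begin{enumerate}
\item[(a)] Every path $\alpha$ from $x$ to $y$ with $|\alpha|<L$ satisfies $\alpha\sim_L\gamma$ for some, possibly constant, geodesic $\gamma$.
\item[(b)] Suppose $y$ is a regular value of $\exp_x$, and $\gamma_0\sim_L\gamma_1$ for all geodesics $\gamma_0,\gamma_1$ from $x$ to $y$ of length less than $r$. Then
$$N_0(x,y;r)\leq1+N_1(x,y;L).$$
\end{enumerate}
\end{lma}

\begin{proof}
Let $\Omega$ be the space of piecewise smooth curves $c:[0,1]\to M$ from $x$ to $y$ with energy $E(c)=\int_0^1|c'|^2<L^2$. Its topology is that of uniform convergence together with $L^2$ convergence of the speed. By \cite[\S16]{Milnor}, $\Omega$ deformation retracts onto a finite dimensional manifold $X$ on which $E:X\to[0,L^2)$ is smooth and proper. The critical points in $X$ are the geodesics of length less than $L$, with their usual index and nullity.

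Curves in $\Omega$ have length less than $L$, and $E$ attains a minimum on each component of $X$. Since $\alpha\in\Omega$, this proves (a).

For (b), take a homotopy realizing $\gamma_0\sim_L\gamma_1$. Using one sufficiently fine partition of $[0,1]$, replace each of its curves by the inscribed broken geodesic, parametrized with constant speed. This fixes $\gamma_0$ and $\gamma_1$ and does not increase length. The vertices and side lengths vary continuously, so we obtain a continuous family in $\Omega$. Hence all geodesics of length less than $r$ lie in one component $X_0$ of $X$.

Since $y$ is a regular value, $E$ has finitely many critical points, all non-degenerate. By \cite[Theorem 3.5]{Milnor}, $X_0$ is homotopy equivalent to a CW complex with one $i$-cell for each of its critical points of index $i$. The $1$-skeleton is a connected graph with at least $N_0(x,y;r)$ vertices and at most $N_1(x,y;L)$ edges, and (b) follows.
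\end{proof}

\section{Volume estimate of simply connected manifolds}

In this section $(M,g)$ and $x_0$ are as in Theorem~\ref{thm:volume}. To apply Lemma~\ref{lma:Morse}(b), we need to contract loops without making them much longer. We use the following fact of Cheeger-Gromoll \cite[\S1]{CG}: in a complete non-compact manifold with $\mathrm{K}\geq0$, every point lies in a compact totally convex set. Such a set contains every geodesic segment whose end points it contains. In particular, all geodesic loops based at $x_0$, whatever their length, lie in a fixed ball $B(x_0,\rho)$.

\begin{lma}\label{lma:loops}
There is $\Lambda>0$ such that for every $L>0$, every closed path $c$ based at $x_0$ with $|c|<L$ satisfies $c\sim_{L+\Lambda}x_0$.
\end{lma}

\begin{proof}
First, there is $\Lambda_0$ such that $\alpha\sim_{\Lambda_0}x_0$ for all closed paths $\alpha$ at $x_0$ with $|\alpha|\leq2\rho+1$. Indeed, these paths are uniformly Lipschitz. By the Arzel\`a-Ascoli Theorem, for any $\eta>0$ finitely many of them are $\eta$-dense in the uniform distance. If $\eta$ is small, interpolation along short geodesics joins any two $\eta$-close ones through loops of uniformly bounded length. Each of the finitely many has a Lipschitz null-homotopy, since $M$ is simply connected.

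Now let $|c|<L$. By Lemma~\ref{lma:Morse}(a) we may assume that $c$ is a geodesic loop, so it lies in $B(x_0,\rho)$. Write $c=c_1\cdots c_m$ with $|c_i|\leq1$. Let $\sigma_i$ be a minimizing geodesic from $x_0$ to the end point of $c_i$, with $\sigma_0$ and $\sigma_m$ constant. The loop $\sigma_{i-1}c_i\sigma_i^{-1}$ has length at most $2\rho+1$. Hence for $\Lambda=\Lambda_0+\rho$,
$$\sigma_{i-1}c_i\ \sim_\Lambda\ (\sigma_{i-1}c_i\sigma_i^{-1})\sigma_i\ \sim_\Lambda\ \sigma_i .$$
It follows that $\sigma_{i-1}c_i\cdots c_m\sim_{L+\Lambda}\sigma_ic_{i+1}\cdots c_m$ for $i=1,\dots,m$. These homotopies, performed in turn, take $c$ to $\sigma_m=x_0$.
\end{proof}

\begin{prop}\label{prop:count}
For all $r\geq\Lambda$ and $x\in B(x_0,r)$,
\begin{equation}\label{pointwise}
V(x,r)\geq\omega_nr^n-2\int_{\{v\in T_xM:\,|v|<8r\}}\tau(v)\,dv .
\end{equation}
\end{prop}

\begin{proof}
Let $y\in B(x,r)$, and let $\alpha,\beta$ be minimizing geodesics from $x_0$ to $x,y$ respectively, so that $|\alpha|<r$ and $|\beta|<2r$. If $\gamma$ is a geodesic from $x$ to $y$ with $|\gamma|<r$, the loop $\alpha\gamma\beta^{-1}$ has length less than $4r$. Since $3r+(4r+\Lambda)\leq8r$, Lemma~\ref{lma:loops} gives
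$$\gamma\ \sim_{8r}\ \alpha^{-1}(\alpha\gamma\beta^{-1})\beta\ \sim_{8r}\ \alpha^{-1}\beta .$$
The last path does not depend on $\gamma$. By Lemma~\ref{lma:Morse}(b) and Sard's Theorem,
$$N_0(x,y;r)\leq1+N_1(x,y;8r)\quad\text{for almost every }y\in B(x,r).$$
Also $N_0(x,y;r)=0$ for $y\notin B(x,r)$. The area formula for $\exp_x$ says that $\int_MN_i(x,y;L)\dvol(y)=\int_{|v|<L}\chi_iJ\,dv$. Integrating in $y$, we obtain
$$\int_{|v|<r}\chi_0J\,dv\leq V(x,r)+\int_{|v|<8r}\chi_1J\,dv .$$
Now \eqref{pointwise} follows from Proposition~\ref{prop:Jac} and $\tau\geq0$.
\end{proof}

It remains to average over the centre $x$.

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Let $U_a=\{v\in T_xM:x\in B(x_0,a),\ |v|<8r\}$. For $s\in[0,1]$, the geodesic flow $v\mapsto\gamma_v'(s)$ maps $U_{\delta r}$ into $U_{9r}$. By Liouville's Theorem it preserves the measure $dv\dvol(x)$ on $TM$. Since $\Ric\geq0$ and $\int_0^1s(1-s)\,ds=\frac16$,
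$$\int_{U_{\delta r}}\tau\leq\frac16\int_{U_{9r}}\Ric(v,v)=\frac{\omega_n(8r)^{n+2}}{6(n+2)}\int_{B(x_0,9r)}\mathcal{R}\dvol .$$
For $x\in B(x_0,\delta r)$ we have $B(x,r)\subset B(x_0,(1+\delta)r)$. Averaging \eqref{pointwise} over these $x$ therefore gives
$$\frac{V(x_0,(1+\delta)r)}{\omega_nr^n}\geq1-\frac{8^{n+2}}{3(n+2)\cdot9^2}\cdot\frac{V(x_0,9r)}{V(x_0,\delta r)}\cdot k(x_0,9r).$$
By volume comparison $V(x_0,9r)\leq(9/\delta)^nV(x_0,\delta r)$, and \eqref{volume} follows.
\end{proof}

\section{Application to gap Theorem}

Let $\pi:(\tilde M,\tilde x_0)\to(M,x_0)$ be the Riemannian universal cover. We mark its balls, volumes and curvature averages with a tilde.

\begin{lma}\label{lma:cover}
If $M$ is complete and $\Ric\geq0$, then $\tilde k(\tilde x_0,r)\leq3^nk(x_0,r)$ for all $r>0$.
\end{lma}

\begin{proof}
Let $m_s(y)$ be the number of points of $\pi^{-1}(y)$ in $\tilde B(\tilde x_0,s)$, and put $m=m_{2r}(x_0)$. For $y\in B(x_0,r)$, lifting a minimizing geodesic from $x_0$ to $y$ gives a bijection $\pi^{-1}(x_0)\to\pi^{-1}(y)$ which moves points by less than $r$. Hence $m_r(y)\leq m\leq m_{3r}(y)$. Since $\pi$ maps $\tilde B(\tilde x_0,r)$ into $B(x_0,r)$, integration over $B(x_0,r)$ and volume comparison give
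$$\int_{\tilde B(\tilde x_0,r)}\mathcal{R}\circ\pi\leq m\int_{B(x_0,r)}\mathcal{R},\qquad mV(x_0,r)\leq\tilde V(\tilde x_0,3r)\leq3^n\tilde V(\tilde x_0,r).$$
The Lemma follows by combining the two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Lemma~\ref{lma:cover}, there are $r_i\to+\infty$ with $\tilde k(\tilde x_0,9r_i)\to0$. Fix $\delta\in(0,1]$, apply Theorem~\ref{thm:volume} to $\tilde M$ with $r=r_i$, and let $i\to+\infty$. The asymptotic volume ratio of $\tilde M$ then satisfies
$$\lim_{r\to+\infty}\frac{\tilde V(\tilde x_0,r)}{\omega_nr^n}\geq(1+\delta)^{-n}.$$
Letting $\delta\to0$ shows that it is at least $1$. By the equality case of the Bishop-Gromov inequality, $\tilde M$ is isometric to $\R^n$. Hence $(M,g)$ is flat.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} Berger, M.; Bott, R., {\sl Sur les vari\'et\'es \`a courbure strictement positive}. Topology 1 (1962), 301--311.

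\bibitem{CL1} Chan, P.-Y.; Lee, M.-C., {\sl Gap Theorem on Riemannian manifolds using Ricci flow}, arXiv:2305.01396.

\bibitem{CL2} Chan, P.-Y.; Lee, M.-C., {\sl Volume growth and gap Theorem for manifolds with non-negative complex sectional curvature}, arXiv:2611.24575.

\bibitem{CLL} Chan, P.-Y.; Lee, M.-C.; Li, M., {\sl Volume growth and integral curvature bound for non-negatively curved three-manifolds}, arXiv:2609.24096.

\bibitem{CG} Cheeger, J.; Gromoll, D., {\sl On the structure of complete manifolds of nonnegative curvature}. Ann. of Math. (2) 96 (1972), 413--443.

\bibitem{DLSST} Deruelle, A.; Lee, M.-C.; Schulze, F.; Simon, M.; Topping, P. M., {\sl PIC1 pinched manifolds are flat or compact}, arXiv:2603.22086.

\bibitem{Drees} Drees, G., {\sl Asymptotically flat manifolds of nonnegative curvature}. Differential Geom. Appl. 4 (1994), 77--90.

\bibitem{ESS} Eschenburg, J.; Schroeder, V.; Strake, M., {\sl Curvature at infinity of open nonnegatively curved manifolds}. J. Differential Geom. 30 (1989), 155--166.

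\bibitem{GY} Gel'fand, I. M.; Yaglom, A. M., {\sl Integration in functional spaces and its applications in quantum physics}. J. Math. Phys. 1 (1960), 48--69.

\bibitem{Green} Green, L. W., {\sl Auf Wiedersehensfl\"achen}. Ann. of Math. (2) 78 (1963), 289--299.

\bibitem{GW} Greene, R. E.; Wu, H., {\sl Gap theorems for noncompact Riemannian manifolds}. Duke Math. J. 49 (1982), 731--756.

\bibitem{Gromov} Gromov, M., {\sl Homotopical effects of dilatation}. J. Differential Geom. 13 (1978), 303--310.

\bibitem{KW} Kapovitch, V.; Wilking, B., {\sl Structure of fundamental groups of manifolds with Ricci curvature bounded below}, arXiv:1105.5955.

\bibitem{LS} Levit, S.; Smilansky, U., {\sl A theorem on infinite products of eigenvalues of Sturm-Liouville type operators}. Proc. Amer. Math. Soc. 65 (1977), 299--302.

\bibitem{Milnor} Milnor, J., {\sl Morse theory}. Annals of Mathematics Studies 51, Princeton University Press, 1963.

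\bibitem{MSY} Mok, N.; Siu, Y.-T.; Yau, S.-T., {\sl The Poincar\'e-Lelong equation on complete K\"ahler manifolds}. Compositio Math. 44 (1981), 183--218.

\bibitem{NR} Nabutovsky, A.; Rotman, R., {\sl Length of geodesics and quantitative Morse theory on loop spaces}. Geom. Funct. Anal. 23 (2013), 367--414.

\bibitem{Ni} Ni, L., {\sl An optimal gap theorem}. Invent. Math. 189 (2012), 737--761.

\end{thebibliography}
\end{document}
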